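# Breaking of rotational symmetry in two-dimensional Gibbsian particle systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Equilibrium states of planar particle systems with short-range interaction inherit the translational symmetry of the interaction, but they have long been expected to lose its rotational symmetry at low temperature. We prove that this happens. The result applies to identical particles without internal degrees of freedom, interacting through a radial pair potential of finite range that consists of a hard core and a narrow attractive well. No reference lattice is imposed, and vacancies, dislocations and grain boundaries all occur with their true Gibbs weights. We show that bond directions have long-range order at low temperature. In particular there is a circle of mutually singular translation-invariant Gibbs measures.

## 1 Introduction

A system of particles with a radial pair potential is invariant under all Euclidean motions, and a basic question is which of these symmetries its Gibbs measures share. In the plane the answer is known for translations. They are conserved, as was shown by J. Fröhlich and C.-E. Pfister [FP] under smoothness assumptions, and by T. Richthammer [Ri1, Ri2] for singular and hard core potentials. For rotations the opposite answer has been expected since the work of N. D. Mermin [Me]. According to J. M. Kosterlitz and D. J. Thouless [KT], D. R. Nelson and B. I. Halperin [NH] and A. P. Young [Yo], a planar solid is a phase in which dislocations are bound in neutral groups and the crystal axes keep their direction over arbitrary distances. The introduction of [Ri2] points out that this has not been proved for any realistic particle system.

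The following is known. Ground states of suitable radial potentials are triangular lattices, by results of R. C. Heitmann and C. Radin [HR] and F. Theil [Th]. At positive temperature, F. Merkl and S. Rolles [MR] and A. Gaál [Ga] proved orientational order in models whose particles are indexed by a perfect lattice. M. Heydenreich, F. Merkl and S. Rolles [HMR] allowed isolated vacancies. S. Aumann [Au] allowed general defects, but needed an energy penalty for them that diverges with the volume; he suggests that a uniform result may require renormalization. Linearized models with dislocations were treated in three dimensions by R. Bauerschmidt et al. [BCHMR] and by A. Giuliani and F. Theil [GT], who pose the planar problem as open even in their linearized setting.

Here we prove the breaking of rotational symmetry for ordinary grand canonical Gibbs measures of a class of radial pair potentials of finite range. The pure hard disc model, for which the question also is open (see [GJ]), is not in this class.

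The proof is a block spin renormalization in the tradition of K. Gawędzki and A. Kupiainen [GK] and T. Balaban [Ba], with polymer activities handled in the manner of D. Brydges [Br]. It rests on three points.

1. Block spins live on a random net with a Euclidean invariant law, which is averaged out at the next scale. So the symmetry is exact at all scales, and only the lattice spacing and the two Lamé constants are renormalized. Random lattices were proposed for a similar purpose in [CFL].
2. Fluctuations are generated by a sampling procedure of finite range, similar to the one in [BK].
3. Defects act as shifts of a Gaussian field. Regions without crystalline structure are enclosed by merging discs as in [Je, Sa], and are then turned into such shifts. Isolated dislocations are suppressed by an elastic version of the logarithmic test function of [MS, FS].

Section 2 contains the results. Section 3 introduces the coarse-grained models, and the lemmas of these two sections are proved in Section 4. The main steps of the proof of Theorem 1 are given in Section 5, and the lemmas used there are proved in Section 6.

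## 2 Results

### 2.1 The model

**Definition 1.** A *narrow well* is a function $U:[0,\infty[\,\to\mathbb R\cup\{\infty\}$ with the following properties. It equals $\infty$ on $[0,0.99[$, is finite and continuous on $[0.99,\infty[$, and vanishes on $[1.01,\infty[$. It attains its minimum $-1$ only at $1$, and it is $C^3$ near $1$ with $U''(1)>0$.

We identify $\mathbb R^2$ with $\mathbb C$. We consider the pair potential $U(|x-y|)$ at inverse temperature $\beta$ and chemical potential $s-3$, where $s>0$. On the torus $\mathbb T=\mathbb R^2/n\mathbb Z^2$, the Gibbs distribution $\mu_n$ has a density proportional to
$$\exp\big(-\beta H^U+\beta(s-3)\,\#\text{particles}\big)$$
with respect to the Poisson process, where $H^U$ is the sum of $U$ over all pairs. Gibbs measures in the plane are defined by the corresponding DLR equations.

A *triangle* consists of three particles with mutual distances at most $1.12$. Different triangles have disjoint interiors (Lemma 1). If $x$ lies in the interior of a triangle whose sides have directions $\vartheta_1,\vartheta_2,\vartheta_3$, we set
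$$\Theta(x):=\tfrac13\big(e^{6i\vartheta_1}+e^{6i\vartheta_2}+e^{6i\vartheta_3}\big).$$
Otherwise $\Theta(x):=0$. Rotating a configuration about $x$ by $\vartheta$ multiplies $\Theta(x)$ by $e^{6i\vartheta}$.

### 2.2 Orientational order

**Theorem 1.** *For every narrow well there is $s_0>0$ with the following property. For all $s\in\,]0,s_0[$ and $\alpha\in\,]0,1[$ there is $\beta_0$ such that*
$$\liminf_{n\to\infty}\ \operatorname{Re}\mu_n\big(\Theta(x)\overline{\Theta(y)}\big)\ \ge\ 1-\alpha\qquad\text{for all }\beta\ge\beta_0\text{ and all }x,y\in\mathbb R^2 .$$

**Theorem 2.** *For the same parameters there is an extremal Gibbs measure $\mu$ that is translation-invariant and satisfies $|\mu(\Theta(0))|\ge1-\alpha$. Its rotations by the angles in $[0,\pi/3[$ are mutually singular Gibbs measures.*

Theorem 2 follows from Theorem 1. On each bounded set the $\mu_n$ have uniformly bounded densities, so a subsequence converges on all local events. The limit is a translation-invariant Gibbs measure. By the ergodic theorem, the averages of $\Theta$ over large discs converge to a tail measurable variable $\Theta_\infty$, and the mean of $|\Theta_\infty|^2$ is at least $1-\alpha$. So in some extremal component $\mu$, the variable $\Theta_\infty$ is a constant of modulus at least $1-\alpha$.

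By [Ri2, Theorem 2 with Lemmas 5 and 7], all Gibbs measures are translation-invariant if the potential is radial, has a hard core and finite range, and is bounded and continuous outside the core. Hence $\mu(\Theta(0))=\Theta_\infty$. The value of $\Theta_\infty$ separates the rotated measures.

### 2.3 Ground states

The assumptions on $U$ enter through the next lemma. For a triangle $T$ with side lengths $l_1,l_2,l_3$ and area $|T|$, let
$$E_T:=\tfrac12\sum_j\big(U(l_j)+1\big)-\tfrac s2+p|T| .$$

**Lemma 1.** *There is $s_0>0$ such that for $s\in\,]0,s_0[$ there are $p>0$, $a_0$ close to $1$, and a quadratic form $\mathsf C_0$ on $2\times2$ matrices, all continuous in $s$, with the following properties.*

*(a) $E_T\ge c\sum_j(l_j-a_0)^2$ for some $c>0$. If $T$ is the image under $1+G$ of the equilateral triangle $T_0$ of side $a_0$, then $E_T=\frac12|T_0|\,\mathsf C_0[G,G]+O(|G|^3)$. The form $\mathsf C_0$ is isotropic, depends only on the symmetric part of $G$, and is positive definite on symmetric matrices.*

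*(b) Triangles have disjoint interiors. If $V$ is the part of $\mathbb T$ that they do not cover, then*
$$H^U-(s-3)\,\#\text{particles}+p|\mathbb T|=\sum_TE_T+p|V|+\sum_xr(x).$$
*Here $r(x)$ is an invariant function of the configuration within distance $3$ of the particle $x$. It vanishes if $x$ is surrounded by six triangles. Otherwise $r(x)+\frac13\sum_{T\ni x}E_T\ge\frac1{10}$.*

## 3 Setting

### 3.1 Scales

With a length $L\ge L_1:=\beta^{1/1000}$ we associate
$$\lambda=\log L,\quad R_j=\lambda^jL,\quad \ell=e^{\lambda^{2/3}},\quad M=e^{\lambda^{1/2}},\quad\tau=\ell^5,\quad\varepsilon=L^{-1/10}.$$
The next scale is $L'=\ell L$, and primes denote the quantities belonging to it. We put $\delta=1/1000$.

Constants $c,K>0$ may change from line to line, and depend only on $U$ and $s$. Asymptotic notation refers to $L\to\infty$ and is uniform in $\beta\le L^{1000}$. We always assume that $\beta$ is large, and that the torus is large compared with the scales considered. For every $K$,
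$$\lambda^K\ll M'/M,\qquad M'=\ell^{o(1)},\qquad\tau'/\tau=\ell^{o(1)},\qquad\ell=L^{o(1)}.\tag{3.1}$$
A quantity is *negligible* if its modulus is at most $\ell^{O(1)}L^{-1/2}$. We write $B(x,r)$ for a disc and $A^{r}$ for the $r$-neighbourhood of a set $A$.

Each scale has two *parameters*. One is a number $\kappa$ with $\kappa/\sqrt\beta\in[\frac12,2]$. The other is an isotropic form $\mathsf C$ as in Lemma 1(a), taken from a fixed compact set of such forms. For matrix fields we write $\langle F,G\rangle=\int\mathsf C[F,G]$ and $\|F\|_{\mathsf C}^2=\langle F,F\rangle$.

All objects below are measurable by construction. We ignore ties and other events of measure zero.

### 3.2 Nets

Start from a Poisson process of intensity $L^{-2}$, and keep the points that have no other point within distance $L$. Give them independent uniform times in $[0,1]$ and colours in $\{1,\dots,J\}$, where $J=\lceil10^6\lambda^8\rceil$. Discard a point if an earlier one within distance $100R_4$ has its colour. Call the result $N^\circ$.

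A *gap* is a component of the $100R_4$-neighbourhood of $\{x:\operatorname{dist}(x,N^\circ)>R_1\}$. In every gap, independently, we insert points one at a time as long as this is possible. Each is uniform among the locations at distance more than $R_1$ from all present points, and gets the first colour not used within distance $100R_4$.

The resulting coloured set $N$ is the *net*, and its points are *nodes*. Its law is denoted by $\pi_L$. Nodes are $L$-separated, every point is within $R_1$ of a node, and nodes of equal colour are $100R_4$-separated.

**Lemma 2.** *For given $y_1,\dots,y_m$, the probability that there are distinct inserted nodes $z_j\in B(y_j,L)$ is at most $e^{-c\lambda^2m}$.*

### 3.3 States and charts

Let $\Lambda=\sqrt\beta\,(\mathbb Z+e^{i\pi/3}\mathbb Z)$, and let $\Gamma$ be its group of orientation preserving symmetries. Two nodes at distance at most $100R_1$ form an *edge*.

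A *labelling* $Y$ assigns $Y_z\in\mathbb C$ to every node. To every edge it assigns either a blank symbol or an element $\gamma_{zz'}=\gamma_{z'z}^{-1}\in\Gamma$ such that
$$d_{zz'}:=\gamma_{zz'}Y_{z'}-Y_z$$
has modulus at most $\sqrt\beta L^2$. One should think of $Y_z$ as the lattice coordinate of the crystal at the point $z$. The *stretch* of an edge is $\big||d_{zz'}|-\kappa|z-z'|\big|$.

A *mark* is a point $x$ carrying a *source* $(b,P)$. Here $b\in\Lambda$ is a Burgers vector, and $P$ is a square integrable matrix field supported in $B(x,R_{10})$. The *size* of the source is $|b|+\|P\|_2$. A *state* consists of a net, a labelling, and a finite set $\mathbf x$ of marks with sources $\sigma$.

States are identified under *gauge transformations* $(g_z)\in\Gamma^N$. These replace $Y_z$ by $g_zY_z$ and $\gamma_{zz'}$ by $g_z\gamma_{zz'}g_{z'}^{-1}$. They also multiply each source from the left by the rotation part of $g_z$, where $z$ is the node nearest to the mark.

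The measure $dY$ is Lebesgue measure on a fundamental domain of $\Gamma$ for each node, times counting measure for each edge. Each of these factors has mass at most $L^K$. For finite sets of points we write $d\mathbf x=\sum_m\frac1{m!}dx_1\cdots dx_m$.

A *chart* on a disc or annulus $B$ consists of a gauge in which all $\gamma_{zz'}$ in $B^{R_2}$ are translations, an angle $\theta$, and displacements $X_z\in\mathbb C$, such that
$$e^{i\theta}d_{zz'}=\kappa(z'-z)+X_{z'}-X_z+\sum_{x_j\in B}e^{i\theta}b_j\,\frac{\angle_j(z,z')}{2\pi}\tag{3.2}$$
for all edges contained in $B$. Here $\angle_j(z,z')$ is the signed angle under which the edge is seen from the mark $x_j$. The *amplitude* of the chart is the maximum of $1$, of all $|X_z|$, and of the total size of the marks in $B$.

**Lemma 3.** *Let all radii lie between $R_2$ and $\ell^{O(1)}L$, and let $1\le a\le L^{1/100}$.*

*(a) Consider two charts of amplitude at most $a$ on a disc. After a global gauge transformation, their angles differ by $O(a/\kappa L)$. Their displacements differ by an infinitesimal rigid motion plus $O(\ell^{O(1)}a^2/\kappa L)$.*

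*(b) Let $B$ be a disc of radius $dL$. If $B(x,R_4)$ has a chart of amplitude at most $a$ for every $x\in B$, then $B$ has one of amplitude at most $\lambda^Kd^4a$. The same holds for an annulus, provided that (3.2) is supplemented by one term with a suitable $b\in\Lambda$ at a prescribed point of the hole.*

*(c) Suppose that a disc of radius at most $R_{17}$ has a chart of amplitude at most $L^{1/100}$, and that all stretches and the total size in it are at most $a$. Then it has a chart of amplitude at most $\lambda^Ka$.*

Let $S(x)$ be the number of marks in $B(x,R_{12})$. We call $x$ *regular* if $S(x)<\tau$, and *wild* otherwise.

**Definition 2.** A state is *admissible* if the following holds at every regular point $x$. The disc $B(x,R_{11})$ has a chart of amplitude at most $L^{1/100}$. In this disc, all stretches and the total size of the marks are at most $M(1+S(x))^{10}$.

### 3.4 Elastic energy

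Let $\rho$ be a fixed smooth radial probability density, rescaled to have support $B(0,L/3)$. Put $\rho_y=\rho(\cdot-y)$ and $Q_yu=\int\rho_yu$. The functions $f_z=\rho_z/\|\rho\|_2^2$ satisfy $Q_{z'}f_z=1_{\{z=z'\}}$ for nodes $z,z'$, and $\|\nabla f_z\|_2\le K$.

Let $B=B(x,r)$ with $r\ge R_4$. Take a chart on a disc that contains $B$ and all marks whose fields $P$ meet $B$. The angle terms of marks outside $B$ are single-valued on $B$, and we absorb them into $X$. Put $\omega(y)=1_{\{|y|>1\}}\nabla\arg(y)/2\pi$ and
$$F=1_B\,e^{i\theta}\Big(\sum_{x_j\in B}b_j\otimes\omega(\cdot-x_j)+\sum_jP_j\Big),\qquad\nu=\sum_{z\in N\cap B}\delta_z+L^{-2}1_{\{|y-x|>r-R_4/2\}}\,dy .$$
The *linear problem* of $B$ is to minimize
$$\mathcal E(u)=\tfrac12\|\nabla u+F\|_{\mathsf C}^2+\tfrac12\int|X_y-Q_yu|^2\,\nu(dy),\qquad u\in H^1(\mathbb R^2;\mathbb R^2),$$
where $X_y=0$ on the continuous part of $\nu$. The Hessian of $\mathcal E$ is $H=A+W$, where $A$ is the Lamé operator of $\mathsf C$ and $W=\int Q_y^*Q_y\,\nu(dy)$.

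For the minimizer $u$, let $w$ be the symmetric part of $\nabla u+F$, and let $\xi_y=X_y-Q_yu$. Define
$$q(y)=\int_0^\infty\operatorname{tr}\big[(A+t)^{-1}-(H+t)^{-1}\big](y,y)\,dt\ \ge0,$$
which is the diagonal of $\log H-\log A$. Let $h_B$ be the convolution of
$$\tfrac12\mathsf C[w,w]+\tfrac12\int|\xi_y|^2\rho_y\,\nu(dy)+\log(2\pi)\sum_{z\in N\cap B}\rho_z+\tfrac12q$$
with a fixed smooth radial probability density supported in the unit disc.

The *energy density* of the state is
$$h(x):=h_{B(x,R_4)}(x)\ \ge 0,$$
computed in the chart that minimizes $\sum_{z\in B(x,R_4)}|X_z|^2$. It is gauge invariant, and covariant under Euclidean motions.

We also use *mixed nets*. These are subsets of $N\cup N'$ such that every point considered is within $R_1$ of a node from $N$ or within $R_1'$ of a node from $N'$. Every node keeps the function $\rho$ of its own scale, and everything else is defined with primed lengths.

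**Lemma 4.** *Let $r\le\ell^{O(1)}L$, let the chart have amplitude $a\le L^{1/100}$, and put $B^\circ=B(x,r-R_4)$.*

*(a) We have $H\ge c\lambda^{-4}L^{-2}$, $\ W\le\mathsf B:=KL^{-2}(1-L^2\Delta)^{-10}$, and $q\le\lambda^KL^{-2}$. If there are no sources, then $|\nabla^ju|\le\lambda^KaL^{-j}$ for $j\le3$, and $h$ is locally Lipschitz in $(\mathsf C,\kappa L)$ with constant $\lambda^Ka^2L^{-2}$.*

*(b) $\int_{B^\circ}|h-h_B|$ is negligible. Without sources, $L^2|h-h_B|$ is negligible pointwise on $B^\circ$. In the same sense, $h_B$ changes negligibly on $B^\circ$ if an infinitesimal rigid motion is added to $X$, or if $(X,F)$ is replaced by $(X+Qg,F-\nabla g)$. A change of nodes or data affects $h_B$ negligibly beyond distance $R_4$. Here all data are assumed to be bounded by $L^K$.*

*(c) Suppose a node $z\in B(x,r-3R_4)$ is added, with labels determined through (3.2) by a displacement $|X_z|\le L^{1/100}$. Then $dY$ corresponds to Lebesgue measure $dX_z$. The weight $\exp(-\int h)$ is multiplied by $(1+\text{negligible})\,\mathsf g_z(X_z)$. Here $\mathsf g_z$ is the Gaussian density with mean $Q_zu$ and covariance $V_z=1+Q_zH^{-1}Q_z^*$, both taken from the linear problem of $B(z,R_4)$ before $z$ is added.*

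*Parts (b) and (c) also hold for mixed nets.*

We call $\eta_z=V_z^{-1/2}(X_z-Q_zu)$ the *innovation* at $z$. In the *Gaussian model* of a linear problem, $u$ is random with mean the minimizer and covariance $H^{-1}$. An additional node then gets the displacement $Q_zu$ plus an independent standard Gaussian vector.

**Lemma 5.** *Add nodes to a mixed net one at a time. Assume that their innovations, and the initial amplitudes within $10R_4'$ of them, are at most $a\le L^{2\delta}$. Then these amplitudes stay below $\ell^{O(1)}a$.*

*If all added nodes lie in $B^\circ$, their displacements differ negligibly from those that the same innovations produce in the Gaussian model of $B$. For independent standard Gaussian innovations conditioned on $|\eta_z|\le L^{2\delta}$, the total variation distance to that model is negligible.*

### 3.5 Local weights and standard laws

Besides marks we use auxiliary points called *atoms*. They carry no source and are not part of the state.

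A *weight* $\Psi(\mathbf x,\mathbf y;d\sigma)$ is a signed measure on the sources of the marks $\mathbf x$. It depends on a finite set $\mathbf y$ of atoms and on $(N,Y)$. Its *norm* is the infimum of the masses of measures $\Pi$ such that $|\Psi|\le\Pi$ for all $Y$. It has *activities* $(p_1,p_2)$ if its norm is always at most $(p_1L^{-2})^{\#\mathbf x}(p_2L^{-2})^{\#\mathbf y}$.

A weight is *$R$-local* if it is a product over the components of $(\mathbf x\cup\mathbf y)^R$, where each factor depends only on the data in its component. We also require the factors to be invariant under translations, and under rotations when the component lies in a disc embedded in $\mathbb T$. The empty product is $1$.

**Definition 3.** A probability law of states is *standard* if it is supported on admissible states and there equals
$$\frac1Z\,\exp\Big(-\int_{\{S<\tau\}}h\Big)\Big(\int d\mathbf y\,\Psi(\mathbf x,\mathbf y;d\sigma)\Big)\,d\mathbf x\,dY\,\pi_L(dN),\tag{3.3}$$
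where $Z>0$ and $\Psi$ is $R_{16}$-local with activities $(\varepsilon,\varepsilon)$.

We will modify states by local operations and include the resulting factors in $\Psi$. The *cost* of an operation is the factor by which it can increase the norm. Writing $\Psi=\psi(Y,\sigma)\Pi(d\sigma)$ with $|\psi|\le1$ gives the following rules.

- Multiplying by a function costs its supremum.
- Integrating out labels costs their total mass.
- Substituting for $Y$ a function of $\sigma$ and of new labels costs nothing.
- Replacing $\sigma$ by one of $m$ functions of $\sigma$ costs $m$. The choice among them may depend on $Y$, but the list may not.

Because of the last rule we sometimes round an angle or a displacement. Rounding is done in the coordinate frame defined by the relevant mark and its nearest node, so it respects Euclidean invariance.

**Lemma 6.** *Let $\Psi$ be $R_{15}$-local with activities $(\varepsilon/10,\varepsilon\ell^{O(1)})$, and put $f(y)=\Psi(\emptyset,\{y\})$. Suppose there is a constant $f_0$ with $|f_0|\le\varepsilon\ell^{O(1)}L^{-2}$ such that*
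$$|(\rho*f)(y)-f_0|\le\tfrac1{10}\varepsilon L^{-2}\tag{3.4}$$
*whenever the state is admissible and has no mark in $B(y,3R_{15})$. Then there is an $R_{16}$-local weight $\tilde\Psi$ with activities $(\varepsilon,\varepsilon)$ such that $\int d\mathbf y\,\Psi=e^{f_0|\mathbb T|}\int d\mathbf y\,\tilde\Psi$ on admissible states.*

**Lemma 7.** *Under a standard law, the expected number of marks is at most $\lambda^K|\mathbb T|/L^2$.*

## 4 Proof of the lemmas from Sections 2 and 3

### 4.1 Ground states: Lemma 1

For $p=0$, the function $E_T$ of the side lengths has a unique and nondegenerate minimum at $(1,1,1)$. This persists for small $p$, and by symmetry the minimizer is equilateral. The minimal value is $-s/2$ at $p=0$ and has positive derivative in $p$. We choose $p$ so that it vanishes. The form $\mathsf C_0$ is invariant under rotation by $2\pi/3$. For quadratic forms on symmetric $2\times2$ matrices this implies isotropy, and (a) follows.

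Join particles at distance at most $1.12$ by a bond. Since $1.12<0.99\sqrt2$, bonds do not cross, and no triangle contains a further particle. Two bonds at a particle enclose an angle larger than $52^\circ$, so all degrees are at most $6$. If six bonds at a particle are shorter than $1.01$, consecutive ones enclose angles between $58.6^\circ$ and $67^\circ$. Their endpoints are then joined, so the particle is surrounded by six triangles.

Let $t(\cdot)$ count the triangles containing a particle or a bond. Counting gives the identity in (b) with
$$r(x)=\tfrac12(6-\deg x)+\tfrac14\sum_{\text{bonds }e\ni x}(2-t(e))\big(U(|e|)+1\big)-\tfrac s6(6-t(x)).$$
If $t(x)<6$, then either $\deg x\le5$, or some bond at $x$ has $U+1=1$. Such a bond either has $t(e)\le1$, or lies in two triangles with $E_T\ge(1-s)/2$. In each case the lower bound holds for $s\le1/10$. $\square$

### 4.2 Nets and charts: Lemmas 2 and 3

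On the event of Lemma 2, the discs $B(y_j,R_1/4)$ are disjoint and contain no point of $N^\circ$. They contain $c\lambda^2m$ disjoint discs of radius $2L$. Independently and with probability $c$, each of these contains exactly one Poisson point, located within $L$ of its centre. Such a point survives the first thinning. Revealing the colours in order of time, it survives the second one with conditional probability at least $1/2$. This proves Lemma 2.

For Lemma 3(a), the nodes in the disc form a connected graph. So the transformation between the two gauges has a constant rotation part, which we remove. If $\vartheta$ is the difference of the angles, (3.2) gives
$$\kappa z+\tilde X_z=e^{i\vartheta}(\kappa z+X_z)+\text{const}.$$
Comparing two nodes bounds $\vartheta$, and expanding $e^{i\vartheta}$ gives the rest.

For (b), rewrite every local chart so that it involves all marks of $B$. This raises its amplitude to at most $Kd^2a$. Now continue one chart along chains of at most $Kd$ overlapping discs, using (a). Differences of angles accumulate linearly and differences of displacements quadratically. On a disc the continuation is single-valued. Around an annulus the angle drifts by much less than $\pi/3$. So the holonomy has no rotation part, and it is a translation $b\in\Lambda$.

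For (c), let $\mathbf n$ be the direction of an edge. Expanding $|d_{zz'}|$ gives $|\mathbf n\cdot(X_{z'}-X_z)|\le3a$. Choose nodes within $R_1$ of the vertices of a triangular grid of spacing $10R_1$. They form uniformly nondegenerate triangles. Passing from triangle to triangle shows that on these nodes $X$ is within $\lambda^Ka$ of an infinitesimal rigid motion. Every other node is joined to two of them in uniformly independent directions. Finally we absorb the rigid motion into $\theta$ and the additive constant. $\square$

### 4.3 Linear problems: Lemmas 4 and 5

*Bounds on $H$ and $W$.* By Fourier transformation, $A\ge-c\Delta$. The Poincaré inequality gives
$$\int_{B(z,2R_1)}|u|^2\le K\lambda^4L^2\Big(|Q_zu|^2+\int_{B(z,2R_1)}|\nabla u|^2\Big).$$
Summing over a cover of bounded overlap yields the lower bound on $H$. For mixed nets it holds with primed quantities. For the bound on $W$, write $Q_yu$ as the scalar product of $(1-L^2\Delta)^5\rho_y$ with $(1-L^2\Delta)^{-5}u$, and use the Cauchy–Schwarz inequality on the support of $\rho_y$.

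*Decay.* We use the argument of [CT]. Conjugating $H$ by $e^\phi$ changes its quadratic form by at most half of that form plus $K\|\nabla\phi\|_\infty^2\|u\|_2^2$, if $L\|\nabla\phi\|_\infty\le1$. So we may take $\|\nabla\phi\|_\infty=c/R_2$. Hence $(H+t)^{-1}$ decays exponentially on the length $R_2$, with prefactor $K/(t+\lambda^{-4}L^{-2})$.

Interior elliptic estimates, which are uniform in $t\ge0$, make these bounds pointwise. They give the bound on $\nabla^ju$ in (a). Applied to $\chi u=H^{-1}[H,\chi]u$ with a cutoff function $\chi$, they also give:

$(*)$ If $Hu=0$ on $B(y,R_4/5)$, and the $H^1$ norm of $u$ there is at most $L^K$, then $|u|+|\nabla u|\le e^{-c\lambda^2}$ on $B(y,R_4/10)$.

*The function $q$.* By the resolvent identity,
$$q(y)=\int_0^\infty\operatorname{tr}\Big(W^{1/2}(A+t)^{-1}\delta_y,\ W^{1/2}(H+t)^{-1}\delta_y\Big)_{L^2}dt.\tag{4.1}$$
Since $W\le\mathsf B$, the first vector has norm at most $K\min\{(tL^2)^{-1/2},(tL^2)^{-1}\}$. The second is no longer than the first, and its norm is also at most $\lambda^K$ by the lower bound on $H$. The derivatives in $\mathsf C$ obey the same bounds up to a factor $\lambda^K$. Differentiating the equation for $u$, and noting that a change of $\kappa$ adds a multiple of $z$ to $X_z$, completes (a).

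If two operators $H_1,H_2$ agree near $y$, the difference of their resolvents is $(H_1+t)^{-1}(W_2-W_1)(H_2+t)^{-1}$. By the decay estimate, agreement on $B(y,R_4/5)$ therefore determines $q(y)$ up to $e^{-c\lambda^2}$.

*Part (b).* Suppose two linear problems have the same data near $y$, up to a rigid motion or a function $g$ as in the statement. After this function is subtracted, the difference of the minimizers satisfies the hypothesis of $(*)$. This gives the invariance and locality statements.

It also compares $h$ with $h_B$ when the same $\theta$ is used. Indeed, absorbing the angle term of a distant mark is a change by such a function $g$, because $\arg$ is harmonic and $\rho$ is radial. By Lemma 3(a), changing $\theta$ perturbs the data, apart from a rigid motion, by $\ell^{O(1)}a^2/L$. So it perturbs the energy by $\ell^{O(1)}a^3/L$, which is negligible. Without sources these estimates are pointwise by (a).

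*Part (c).* Given the other labels, (3.2) determines $Y_z$ and the new $\gamma$'s up to the gauge at $z$. The $\gamma$'s lie in $\Gamma$, because the angle terms around a closed path add up to an element of $\Lambda$. This identifies $dY$ with $dX_z$.

In the linear problem of $B$, completing the square shows that $\min\mathcal E$ increases by $\frac12|\eta_z|^2$. The integral of $q$ increases by $\log\det V_z$. So $\int h_B$ increases exactly by minus the logarithm of the Gaussian density. Part (b) and $(*)$ transfer this to $h$. $\square$

For Lemma 5, fix a point and a linear problem centred there. Adding a node changes the minimizer by at most $\ell^{O(1)}|\eta_z|$, and by a negligible amount beyond distance $R_4'$. Only $\ell^{O(1)}$ nodes are that close. As long as the amplitudes are below $L^{1/100}$, the innovations of these nodes in the fixed problem differ negligibly from the given ones. The first two assertions follow by induction over the nodes. The last one follows because the successive conditional laws are at negligible total variation distance. $\square$

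### 4.4 Resummation: Lemma 6

Put $V(y)=f(y)1_{\{\operatorname{dist}(y,\mathbf x)>2R_{15}\}}$ and
$$\Psi_1(\mathbf x,\mathbf y)=\sum_{\mathbf y_1\subset\mathbf y}\Psi(\mathbf x,\mathbf y\setminus\mathbf y_1)\prod_{y\in\mathbf y_1}(-V(y)).$$
Then $\int d\mathbf y\,\Psi=e^{\int V}\int d\mathbf y\,\Psi_1$. The weight $\Psi_1$ is $R_{15}$-local, and it vanishes whenever a component contains a single atom and nothing else.

Call two atoms adjacent if their distance is at most $2R_{15}$. Choose a uniformly random maximal matching of the atoms. Keep one random atom of each matched pair, and integrate out all other atoms. Each of these lies within $4R_{15}$ of a kept atom or of a mark. So the result is $R_{16}$-local. A kept atom with its partner has activity $\varepsilon^2\ell^{O(1)}$. The unmatched atoms cost $\exp(\varepsilon\ell^{O(1)})\le2$ per kept atom or mark.

Finally, $\int V=f_0|\mathbb T|+\int(\rho*V-f_0)$. The part of the last integral within $3R_{15}$ of the marks costs $2$ per mark. We expand the exponential of the remaining part by
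$$e^{\int g}=\int d\mathbf y\prod_{y\in\mathbf y}g(y),\tag{4.2}$$
setting $g=0$ where (3.4) fails. This adds atoms of activity $\varepsilon/10$. $\square$

### 4.5 Number of marks: Lemma 7

We use the Kotecký–Preiss criterion in the form of [Ue]. Suppose that hard core polymers $\gamma$ with a signed measure $\mathsf m$ satisfy
$$\int 1_{\{\gamma'\text{ incompatible with }\gamma\}}\,e^{\#\gamma'}\,d|\mathsf m|(\gamma')\le\#\gamma .$$
Then their partition function is positive, and the modulus of its logarithm is at most $\int e^{\#\gamma}d|\mathsf m|$.

For connected sets of atoms the criterion follows by summing over spanning trees, because $\varepsilon\lambda^{32}\ll1$. Thus $\int d\mathbf y\,\Psi(\emptyset,\mathbf y)\ge e^{-|\mathbb T|/L^2}$.

On a large torus there is a periodic perfect lattice of arbitrarily small strain. Restrict (3.3) to states without marks whose labels are within distance $1$ of those of this lattice. This gives $Z\ge\exp(-\lambda^K|\mathbb T|/L^2)$.

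On the other hand $h\ge0$, and $dY$ has mass at most $\exp(\lambda^K|\mathbb T|/L^2)$. So the mean of $e^{\#\mathbf x}$ is at most $\exp(\lambda^K|\mathbb T|/L^2)$, and Jensen's inequality concludes the proof. $\square$

## 5 Proof of Theorem 1: Main steps

We construct a Markov chain. It starts with a particle configuration of law $\mu_n$, and continues with states at the scales $L_1$, $L_2=L_1'$, and so on. We show that all these states have standard laws.

In Sections 5.1 to 5.4 we assume a standard law at scale $L$ and construct the transition to scale $L'$. All operations commute with Euclidean motions.

### 5.1 Filling the holes

Let $\mathcal H$ be the set of points $x$ for which $B(x,L')$ contains at least $12\tau'$ marks. Its neighbourhood will be wild at the next scale. We remove all other wild regions.

**Lemma 8.** *There is an operation that keeps the positions of the marks, changes labels and sources only in a family of disjoint discs, and has the following properties.*

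*(a) If one of these discs has radius $dL$, then $d=\ell^{o(1)}$, and the disc contains at least $d\tau/\lambda^K$ marks.*

*(b) Afterwards every field $P$ is supported within $L'$ of its mark. Every disc of radius at most $R_{15}'$ outside $\mathcal H^{3L'}$ has a chart of amplitude $\ell^{O(1)}$. The total size in such a disc is at most $\lambda^KMm^{10}$, where $m$ is the number of marks within $L'$ of it.*

*(c) The new law has the form (3.3), with $h$ integrated over $\Omega=\mathbb T\setminus\mathcal H^{R_5'}$ and with an $R_6'$-local weight. The cost is $K$ per mark.*

Here and below, admissibility of the original state is viewed as a product of local conditions. Those near marks are included in the weight. The others remain as explicit indicator functions.

### 5.2 Exchanging the nets

Let $\mathsf C',\kappa'$ be new parameters, to be fixed in Lemma 12, with
$$|\mathsf C'-\mathsf C|+L|\kappa'-\kappa|\le\varepsilon\ell^{o(1)}.\tag{5.1}$$
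Let $T$ be the energy density at scale $L$ for the new parameters minus the one for the old parameters. From now on charts and energies use the new parameters. This produces a factor $\exp\int_\Omega T$. At distance more than $3L'$ from the marks we expand it by (4.2) into *tuning atoms*.

Draw an independent net $N'$. Its nodes in $\mathcal H^{R_6'}$ get uniform labels and blank edges. The other nodes are added to $N$ in the order of their colours, with independent standard Gaussian innovations conditioned to have modulus at most $L^\delta$. Then $N$ is forgotten.

To compute the resulting law, we regard the old nodes outside $\mathcal H^{R_7'}$ as having been added last. We order them by the colour of the nearest node of $N'$, and within one Voronoi cell by their distance from that node. Their innovations $\eta$ become the variables of integration.

**Lemma 9.** *Put $\Omega'=\mathbb T\setminus\mathcal H^{R_8'}$. The new state has charts of amplitude at most $L^{2\delta}$ on all discs of radius at most $R'_{15}$ outside $\mathcal H^{R'_7}$. On such states its law is*
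$$\frac1{Z}\exp\Big(-\int_{\Omega'}h'\Big)\ \mathbb E\Big[\int d\mathbf y\,\hat\Psi\prod_z(1+k_z)\Big]\,d\mathbf x\,dY'\,\pi_{L'}(dN'),\tag{5.2}$$
*where the terms have the following meaning.*

- *$\mathbb E$ averages over $N$, and over independent standard Gaussian $\eta$'s conditioned to have modulus at most $L^{2\delta}$.*
- *$\hat\Psi$ is $2R_{14}'$-local as a function of $(N,\eta,N',Y')$. Both of its activities are $\varepsilon\ell^{O(1)}$, uniformly in $\eta$.*
- *The product runs over the nodes $z\in N'$ at distance more than $R_{14}'/2$ from all marks.*
- *The factor $1+k_z$ depends only on the data within $2R_{13}'$ of $z$. It is the product of a factor $1+\text{negligible}$ and two indicators. The first says that the old state is admissible in the Voronoi cell of $z$. The second says that the innovation used when $z$ was added has modulus at most $L^\delta$.*

### 5.3 Treating the marks

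We apply three operations in succession. The fields that they use are specified in Section 6.3.

**(1) Creation.** For an edge $e$ of $N'$ outside $\mathcal H^{R_9'/2}$, let $m_e$ be the number of marks within $R_5'$ of it. Call $e$ *overstretched* if its stretch $\mathrm{st}(e)$ exceeds $\max\{M',\sqrt{MM'}\,m_e^{10}\}$. For every such edge create $24\lceil(\mathrm{st}(e)/M')^{1/10}\rceil$ marks, uniformly within $L'$ of its midpoint. They have $b=0$, and one of them carries a field that lowers the energy.

**(2) Isolated marks.** A mark is *isolated* if there is now no other mark within $R_9'$. An isolated mark with $b=0$ is deleted from the state, and in (5.2) it becomes an atom. An isolated mark with $b\ne0$ receives an additional field that lowers the energy.

**(3) Merging.** Call two marks adjacent if their distance is at most $R_9'$. Choose a uniformly random maximal matching. Attach every unmatched mark that is not isolated to the nearest matched one. Unmatched marks are not adjacent to each other, so this gives groups of between $2$ and $12$ marks. Replace every group by one mark, located at a random member of its matched pair, which carries the combined source.

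**Lemma 10.** *The resulting state is admissible at scale $L'$, and all points of $\mathcal H^{R_{12}'/2}$ are wild. On admissible states its law has the form (5.2), with the following changes. The set $\Omega'$ is the set of regular points. The product runs over the nodes at distance more than $R_{14}'$ from all marks and deleted marks. The weight $\hat\Psi$ is $3R_{14}'$-local with activities $(\varepsilon'/10,\varepsilon\ell^{O(1)})$ at scale $L'$.*

### 5.4 Averaging and choice of the parameters

**Lemma 11.** *After these operations, the expectation in (5.2) equals $\int d\mathbf y\,\Psi'$ on admissible states. Here $\Psi'$ is an $R_{15}'$-local weight with activities $(\varepsilon'/10,\varepsilon\ell^{O(1)})$. Its atoms are old atoms, tuning atoms, deleted marks, and further atoms of activity $O(L^{-1/3})$.*

**Lemma 12.** *There are an isotropic form $\mathsf C'$ and a number $\kappa'$ satisfying (5.1) such that $\Psi'$ satisfies the hypothesis of Lemma 6 at scale $L'$.*

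By Lemma 6 the law at scale $L'$ is standard. The sum of the right-hand sides of (5.1) over all scales tends to $0$ as $\beta\to\infty$. So the parameters stay in their allowed range, and the construction can be iterated.

### 5.5 The first scale

At a regular point $x$ of the state at scale $L_k$, let $\Theta_k(x)=e^{6i\theta}$, where $\theta$ is the angle of the chart that defines $h(x)$. This quantity is gauge invariant.

**Lemma 13.** *There is a translation-covariant transition from particle configurations to states at scale $L_1$ that maps $\mu_n$ to a standard law. At every regular point, $|\Theta(x)-\Theta_1(x)|\le L_1^{-1}$.*

### 5.6 Final steps of the proof

Fix $x,y$. Choose $k_*$ with $L_{k_*}\ge|x-y|$, and take $n$ large enough for the first $k_*$ scales.

At each scale the wild set has area at most $\pi R_{12}^2\,\#\mathbf x/\tau$. By Lemma 8(a), the discs of that lemma have total area at most $\ell^{o(1)}L^2\,\#\mathbf x/\tau$. The chain is translation-invariant. So by Lemma 7, a given point lies in one of these two sets at scale $L_k$ with probability at most $\ell_k^{-4}$.

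Suppose that $x$ avoids both sets at all scales. By Lemma 10, $x$ is then far from $\mathcal H$ in every step. Near $x$ the old and the new nodes have a common chart of amplitude at most $L^{2\delta}$, and the operations of Section 5.3 preserve its angle. So Lemma 3(a) gives
$$|\Theta_k(x)-\Theta_{k+1}(x)|\le L_k^{-1/2}.$$
If the same holds for $y$, then also $|\Theta_{k_*}(x)-\Theta_{k_*}(y)|\le L_{k_*}^{-1/2}$. Together with Lemma 13 this shows that
$$|\Theta(x)-\Theta(y)|\le5\sum_{k\ge1}L_k^{-1/2}\qquad\text{and}\qquad|\Theta(x)|\ge1-L_1^{-1}$$
with probability at least $1-2\sum_{k\ge1}\ell_k^{-4}$.

Both series are independent of $x$ and $y$. Since $\log L_{k+1}\ge\log L_k+1$, they tend to $0$ as $\beta\to\infty$. This proves Theorem 1. $\square$

## 6 Proof of the lemmas from Section 5

### 6.1 Filling the holes: Lemma 8

*The discs.* Let $\mathcal W$ be the set of wild points outside $\mathcal H$. Start from $\mathcal W^{R_{13}}$, and repeatedly replace each connected component by its circumscribed disc, until the discs are disjoint.

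Fix a maximal $2R_{12}$-separated subset of $\mathcal W$. Each of its points accounts for $\tau$ marks, and different points account for different marks. So a disc of radius $L'/4$ contains at most $12\tau'/\tau=\ell^{o(1)}$ of these points. The circumradius of a connected union of discs is at most the sum of their radii. Hence at every stage, the radius of a disc is at most $2R_{13}$ times the number of these points in it.

It follows that no component ever reaches diameter $L'/10$, and that (a) holds. We use those discs whose distance from $\mathcal H$ is at least $L'$. They cover all wild points outside $\mathcal H^{2L'}$.

*New labels.* Let $D$ be such a disc, with radius $r=dL$. Let $D_1$ and $D_2$ be the concentric discs of radii $r-R_{13}/2$ and $r-R_{13}/4$. All points of $D\setminus D_1$ are regular. The mark $x_0$ nearest to the centre lies in $D_1$.

By Lemma 3, the annulus $D\setminus D_1$ has a chart of amplitude at most $\lambda^Kd^4M\tau^{10}$, with an additional Burgers vector $b$ at $x_0$. Erase the sources in $D_1$, and give $x_0$ the source $(b,0)$. Draw new displacements in $D_1$ uniformly from the unit disc. Define the labels of the nodes in $D_1$ and of the edges meeting $D_1$ by (3.2). This yields a chart on $D$.

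*Removing the energy.* Let $u,w,\xi$ solve the linear problem of $D$. Put $g=\sum\xi_zf_z$, where the sum runs over the nodes within $L$ of $D_2$. Give $x_0$ the field $P$ defined by
$$e^{i\theta}P=-1_{D_2}w-\nabla g .$$
In the new problem, the competitor $u+g$ has no energy in $D_2$, and at most the previous energy elsewhere. Outside $D_2$ the previous energy density is that of the original state, up to a negligible error by Lemma 4(b). By the same lemma, $P$ has a negligible effect near $\partial D$ and beyond. Adding the normalization terms, we obtain
$$\int_Dh_{\rm new}\le\int_{D\setminus D_1}h_{\rm old}+\lambda^Kd^2.\tag{6.1}$$
We actually compute $P$ from $\theta$ and $X$ rounded to precision $1/L$. This changes (6.1) negligibly.

The new source has size at most $\lambda^Kd^5M\tau^{10}$. By (a), this is at most $\lambda^KM$ times the tenth power of the number of marks in $D$. All other nonzero sources outside $\mathcal H^{2L'}$ sit at regular points, where Definition 2 applies. Summing, and using Lemma 3, gives (b).

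*Cost.* Four items each cost at most $\exp(\lambda^Kd^2)$: the integration over the erased labels, the density of the new labels, the inequality (6.1), and the choice of $b$ and of the rounded data. Since $\lambda^Kd^2\ll d\tau/\lambda^K$, together they cost at most $2$ per mark in $D$. Expressing the sources in the gauge of the chart costs $6$ per mark.

The discs are determined by the marks within distance $3L'$. The energy outside $\Omega$ is nonnegative and lies within $2R_5'$ of marks, so it can be moved into the weight at no cost. This proves (c). $\square$

### 6.2 Exchanging the nets: Lemma 9

Away from the marks, admissibility and Lemmas 3(c) and 4(a) give
$$|T|\le\varepsilon\ell^{o(1)}L^{-2}.$$
We set $T(y)=0$ if the state is not admissible at $y$. Within $3L'$ of a mark, the integral of $|T|$ over $\Omega$ is at most $\varepsilon\ell^{O(1)}$, by Lemma 8(b). This costs $2$ per mark.

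Regard $N$ as a mixed net. On and near $\Omega$ the labels of its longer edges are determined by the charts, and $h$ changes negligibly. Lemma 5 bounds the amplitudes by $\ell^{O(1)}L^\delta$ after the nodes of $N'$ have been added.

Let $N_*$ consist of the added nodes of $N'$ and of the old nodes in $\mathcal H^{R_7'}$. Apply Lemma 4(c) to each node, first in the order in which $N'$ is added to $N$, and then in the order in which the old nodes are added to $N_*$. This gives
$$e^{-\int_\Omega h(N)}\prod_{z\in N'\cap N_*}\mathsf g_z\ =\ e^{-\int_\Omega h(N_*)}\prod_{z\in N\setminus N_*}\mathsf g_z\ \prod_z(1+\text{negligible}).\tag{6.2}$$
Every factor in the last product is a function of the data within $3R_4'$ of its node.

On the support of the law, the innovations on the right-hand side are at most $\ell^{O(1)}L^\delta<L^{2\delta}$. So we may integrate over all $|\eta_z|\le L^{2\delta}$, provided that we keep the indicators which describe this support. Lemma 5 ensures that all charts exist on the enlarged domain. The normalizing constants of the conditioned Gaussians are again factors $1+\text{negligible}$.

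Voronoi cells of the same colour do not influence each other. Each colour extends the range of dependence by at most $3R_4'$. So an old label depends only on the data within distance $3J'R_4'\le R_{13}'$. This gives the asserted locality.

Far from the marks we collect the indicators and error factors of each cell into $1+k_z$. Near the marks we include them in $\hat\Psi$, at cost $2$ per mark. There we also set $\hat\Psi=0$ if the labels of $N_*$ violate the amplitude bound. Referring the sources to the nodes of $N'$ costs $6$ per mark.

On $\Omega'$ we have $h(N_*)=h'$. On $\Omega\setminus\Omega'$ the energy is nonnegative, and we move it into $\hat\Psi$.

It remains to integrate over the labels of the old nodes in $N_*$ and of their edges. Take a maximal $2L'$-separated subset of $\mathcal H$. Each of its points accounts for at most $\lambda^K\ell^4$ such nodes and edges, and for at least $12\tau'\ge\ell^5$ marks. So this integration costs at most $2$ per mark. $\square$

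### 6.3 Treating the marks: Lemma 10

Adding a field $G$ to $F$ changes $\min\mathcal E$ by at most
$$\langle G,w\rangle+\tfrac12\|G\|_{\mathsf C}^2,\tag{6.3}$$
as one sees by keeping $u$ fixed. By Lemma 4(b), the same holds for $\int h'$ up to a negligible error. We write $\mathsf C^{-1}$ for the inverse of $\mathsf C$ on symmetric matrices.

*Creation.* Let $e=zz'$ have direction $\mathbf n$. With all functions taken at scale $L'$, put
$$\Sigma_e=\mathbf n\otimes\mathbf n\int_{[z,z']}\rho_y\,dy,\qquad G_e=\mathsf C^{-1}\Sigma_e+\nabla\big((f_{z'}-f_z)\mathbf n\big).$$
Then $\|G_e\|_2\le\lambda^K$ and $\int\Sigma_e:\nabla u=\mathbf n\cdot(Q_{z'}u-Q_zu)$. The Euler–Lagrange equation gives $\langle\nabla(f_z\mathbf n),w\rangle=\mathbf n\cdot\xi_z$. Therefore
$$\langle G_e,w\rangle=\mathbf n\cdot(X_{z'}-X_z)+\int\Sigma_e:F.\tag{6.4}$$

The right-hand side differs from $\pm\mathrm{st}(e)$ by at most $\lambda^K(1+Mm_e^{10})$. This remains true after fields of norm $\lambda^K$ have been added for all nearby edges. For an overstretched edge, this error is $o(\mathrm{st}(e))$ by (3.1).

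We give one new mark the field $\mp e^{-i\theta}G_e$, with $\theta$ rounded to precision $1/L$. By (6.3), this lowers the energy by at least $\mathrm{st}(e)/2$. That is a gain of at least $L^{-10}$ per new mark. The choices of the edge, the sign and the rounded angle, together with the density of the positions, cost at most $L^3$ per new mark. So new marks have activity less than $\varepsilon$.

*Isolated marks.* An isolated mark, say at $0$, is not in a disc of Lemma 8. So its size is at most $2^{10}M$, and its field is supported in $B(0,R_{10})$. No edge near it is overstretched, so the amplitude near it is $\ell^{o(1)}$.

Let $b=0$, and let $w_0$ belong to the linear problem without the source. Then $|w_0|\le\ell^{o(1)}/L'$ by Lemma 4(a). The minimal energy is a convex function of $F$. So deleting the source raises it by at most $|\langle e^{i\theta}P,w_0\rangle|\le\ell^{-1+o(1)}$. This costs a factor $2$.

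Let $b\ne0$. Choose a smooth radial function $g$ that equals $1$ for $|y|\le\ell^{1/3}L$, vanishes for $|y|\ge\ell^{2/3}L$, and satisfies
$$|\nabla^jg(y)|\le \frac K{|y|^j\log\ell}\qquad(j=1,2).$$
For a unit vector $\mathbf n$, let $\Sigma$ be the cofactor matrix of the Hessian of $(\mathbf n\cdot y)g(y)$. This field is symmetric and divergence free. It vanishes on the support of $P$, and $\|\Sigma\|_2^2\le K/\log\ell$. Since $\omega$ has circulation $1$, integration by parts gives
$$\int\Sigma:w=\int\Sigma:(e^{i\theta}b\otimes\omega)=|b|$$
for the appropriate unit vector $\mathbf n$ orthogonal to $e^{i\theta}b$.

We add $G=-(\log\ell)\,\mathsf C^{-1}\Sigma$ to $F$, with $\theta$ rounded to precision $1/\ell$. The rounding changes (6.3) by at most $\ell^{-1+o(1)}$. So the energy decreases by at least
$$(|b|-K)\log\ell\ \ge\ \tfrac12\sqrt\beta\,\log\ell .$$
The activity of the mark becomes $\varepsilon\ell^{O(1)-\sqrt\beta/2}$, which is much smaller than $\varepsilon'$.

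*Merging.* By definition of $\mathcal H$, at least $\tau'$ marks remain within $3R_9'$ of each of its points. So all of $\mathcal H^{R_{12}'/2}$ is wild. We move the nonnegative energy of the new wild set into the weight. A group within $R_{11}'$ of $\mathcal H$ then simply gets the source $0$.

Consider any other group, with members $x_j$ and new position $x_0$. Let $\chi$ be a smooth radial cutoff that vanishes on $B(x_0,3R_9')$ and equals $1$ outside $B(x_0,4R_9')$. The function
$$g=\frac\chi{2\pi}\sum_jb_j\arg\frac{\cdot-x_j}{\cdot-x_0}$$
is single-valued. Put
$$b=\sum_jb_j,\qquad P=\sum_j\big(P_j+b_j\otimes\omega(\cdot-x_j)\big)-b\otimes\omega(\cdot-x_0)-\nabla g,$$
and replace $X_z$ by $X_z+e^{i\theta}Q_zg$.

The field $P$ is supported in $B(x_0,R'_{10})$. Since $\arg$ is harmonic, the labels change only in $B(x_0,5R_9')$. They change by a translation, which preserves $dY'$. By Lemma 4(b), the energy changes negligibly. The new size, and the change of every stretch, are at most $\lambda^K$ times the total size of the group.

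We integrate over the positions of the other members. A group has at least two members, so its activity is $\varepsilon^2\ell^{O(1)}\ll\varepsilon'$.

*Admissibility.* Let $x$ be regular for the new state, and write $S'=S'(x)$. The required chart exists by Lemma 9. Before merging there were at most $12S'$ marks in $B(x,2R_{11}')$. By Lemma 8(b), the total size near $x$, and the changes of stretches caused by merging, are at most $\lambda^KMS'^{10}$.

An edge near $x$ that was not overstretched had stretch at most $\max\{M',\sqrt{MM'}(12S'+1)^{10}\}$. An overstretched edge created so many marks that $\mathrm{st}(e)\le M'(S'/2)^{10}$. By (3.1), the bounds of Definition 2 follow.

Conversely, away from all marks, admissibility implies that the charts of Lemma 9 exist and that no edge is overstretched. So no further condition appears there. Near marks and deleted marks, we include in $\hat\Psi$ the conditions describing the three operations and the remaining factors $1+k_z$. $\square$

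### 6.4 Averaging: Lemma 11

We set $k_z=0$ if the new labels violate the conditions of Definition 2 with $S'=0$ somewhere in $B(z,R_{14}'/2)$. This changes nothing on admissible states. Otherwise we apply Lemma 5 to the old nodes on which $k_z$ depends, directly or indirectly.

In the Gaussian model, the linearized stretch of an old edge has mean at most $\ell^{-1+o(1)}$ in modulus, by Lemma 4(a). Its variance is at most $\lambda^K$, because $H\ge A$. The innovation used when $z$ was added is, up to a negligible error, Gaussian with mean and variance at most $\ell^{O(1)}$. So $k_z$ is negligible outside an event of $\eta$-probability $e^{-M}$, and always $|k_z|\le1$.

Any $m$ nodes contain $m/\lambda^K$ nodes whose exceptional events are independent. Hence for every $N$ and every set $\mathcal Z$ of nodes,
$$\mathbb E_\eta\prod_{z\in\mathcal Z}|k_z|\le L^{-\#\mathcal Z/3}.$$
Expand $\prod(1+k_z)$, and represent every chosen node by an atom placed uniformly in $B(z,L'/3)$. The average over $\eta$ factorizes over components, because different components involve different innovations.

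It remains to average a product $G(N)$ of local factors over the old net. For a set $\mathcal K$ of gaps of $N^\circ$, let $N_{\mathcal K}$ be obtained by filling only these gaps. Define a local factor to be $0$ if an unfilled gap meets its region. By inclusion and exclusion,
$$G(N)=\sum_{\mathcal K}\ \sum_{\mathcal K_1\subset\mathcal K}(-1)^{\#(\mathcal K\setminus\mathcal K_1)}G(N_{\mathcal K_1}).$$

Represent every node inserted into a gap of $\mathcal K$ by an atom placed uniformly within $L/3$ of it. Whether a given set is a gap, and how it is filled, depends only on the randomness within $R_5$ of these atoms. So the expectation factorizes over the components of radius $R_{15}'$. By Lemma 2, the new atoms have activity $\ell^{O(1)}e^{-c\lambda^2}$.

All averages are over Euclidean invariant laws, so the factors remain invariant. $\square$

### 6.5 Choice of the parameters: Lemma 12

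*Step 1: an invariant functional.* Let $\mathsf B'$ be the operator of Lemma 4(a) at scale $L'$. Let $\zeta$ be the centred Gaussian field with covariance $(A+\mathsf B')^{-1}$. Its law is Euclidean invariant.

Take a point $y$, an angle $\theta$, a phase $\varphi\in\mathbb C$ and a smooth vector field $v$. Give the nodes of $N^\circ$ near $y$ the labels
$$Y_z=\varphi+e^{-i\theta}\big(\kappa(z-y)+Q_z(\zeta+v)+\xi_z\big),\qquad\gamma_{zz'}=\mathrm{id},$$
with independent standard Gaussian vectors $\xi_z$. Let $\chi$ be the indicator that no gap meets $B(y,R_{17})$, and that the state is admissible for the old parameters on $B(y,2R_{16})$. With the old weight $\Psi$ and $\tilde P=e^{i\theta}P$, define
$$\Phi(\theta,\varphi,v)=\mathbb E\Big[\chi\,\Psi(\emptyset,\{y\})+\int\chi\,1_{\{b=0\}}\,e^{-\langle\tilde P,\nabla(\zeta+v)\rangle-\frac12\|\tilde P\|_{\mathsf C}^2}\,\Psi(\{y\},\emptyset;d\sigma)\Big].$$
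This functional involves only the old parameters. Let $\Phi'$ be the same expression with the new parameters, plus $\mathbb E[\chi T(y)]$.

The exponential shifts the mean of $\zeta$ and multiplies the total mass by at most $\exp|\langle\tilde P,\nabla v\rangle|$. The indicator $\chi$ enforces $\|P\|_2\le2^{10}M$. The relevant labels form a Gaussian vector of dimension at most $\lambda^K$, with covariance between $1$ and $\lambda^K$.

Consequently, perturbing their mean or covariance, or $\tilde P$, by $t$ changes $\Phi$ or $\Phi'$ by at most $t\varepsilon\ell^{O(1)}L^{-2}$, for the fields $v$ considered below. In particular,
$$\Phi'=\Phi+\mathbb E[\chi T(y)]+O(\varepsilon^{3/2}L^{-2}).\tag{6.5}$$

*Step 2: expansion.* Suppose that
$$|\nabla^jv|\le M'^2L'^{-j}\qquad(j\le3)\tag{6.6}$$
near $y$. Absorb $v(y)$ into $\varphi$, and the antisymmetric part of $\nabla v(y)$ into $\theta$. As in Lemma 3(a), this leaves a perturbation with $t=\ell^{O(1)}/L$.

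Only the restriction of the remaining field to $B(y,R_{17})$ matters. Cut it off smoothly outside this disc, and call the result $\tilde v$. Its Cameron–Martin norm with respect to $\zeta$ is at most $\ell^{-1+o(1)}$. By the Cameron–Martin formula, $\Phi$ is analytic in $\tilde v$, and it is bounded by $\varepsilon\ell^{o(1)}L^{-2}$ on the complex ball of radius $1/M$ in this norm.

Let $\mathsf e$ be the symmetric part of $\nabla v(y)$. Taylor expansion of $v$ and Cauchy's estimates give
$$\Phi=c_0(\varphi)+c_1(\varphi)[\mathsf e]+c_2(\varphi)[\mathsf e,\mathsf e]+c_3(\varphi)[\nabla^2v(y)]+O(\varepsilon\ell^{-3+o(1)}L^{-2}).\tag{6.7}$$
Here $\varphi$ is the shifted phase, and the tensors are expressed in the frame rotated by $\theta$. The coefficients $L^2c_0$, $Lc_1$, $c_2$ and $c_3$ are bounded by $\varepsilon\ell^{o(1)}$. The same expansion holds for $\Phi'$.

By Euclidean invariance of $\Psi$, the coefficients depend neither on $y$ nor on $\theta$. By gauge invariance, they are $\Lambda$-periodic in $\varphi$, and their averages $\bar c_j$ over a period are invariant under rotation by $\pi/3$. Hence:

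- $\bar c_1$ is a multiple of the trace;
- $\bar c_2$ is isotropic;
- $\bar c_3=0$, because rotation by $\pi$ reverses its sign.

*Step 3: the new parameters.* Using the coefficients of $\Phi$, define
$$\mathsf C'=\mathsf C-2\bar c_2,\qquad(\kappa'-\kappa)\,\mathsf C[1,\cdot\,]=\bar c_1 .$$
Both sides of the second equation are multiples of the trace, and (5.1) holds.

Let $v(x)=\mathsf e(x-y)$ with a constant symmetric matrix $\mathsf e$ as in (6.6). By $(*)$, adding $v$ to the data adds $\mathsf e$ to $w$ near $y$. The contribution of $\zeta$ and $\xi$ to $w$ has mean zero. Passing from $\kappa'$ to $\kappa$ adds $(\kappa'-\kappa)1$ to $w$. Without a mark, $\chi=1$ except with probability $e^{-c\lambda^2}$. Therefore
$$\mathbb E[\chi T(y)]=\text{const}+\tfrac12(\mathsf C'-\mathsf C)[\mathsf e,\mathsf e]-(\kappa'-\kappa)\mathsf C[1,\mathsf e]+O(\varepsilon^{3/2}L^{-2}).$$
By (6.5), the averaged linear and quadratic terms in the expansion of $\Phi'$ cancel, up to the error in (6.7). Let $f_0$ be the averaged constant term of $\Phi'$.

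*Step 4: the activity of a single atom.* Consider an admissible state at scale $L'$ without marks in $B(y_0,3R_{15}')$. Take a chart of amplitude at most $\lambda^KM'$ on $B(y_0,R_{15}')$, in a gauge where
$$Y_z=\varphi_0+e^{-i\theta}\big(\kappa'(z-y_0)+X_z\big).$$
Let $u$ be the field of its Gaussian model. With $G=(A+\mathsf B')^{-1}$ we have
$$H^{-1}-G=G(\mathsf B'-W)G+G(\mathsf B'-W)H^{-1}(\mathsf B'-W)G,$$
which lies between $0$ and $\lambda^KG\mathsf B'G$.

So $u=\zeta+v$ with an independent Gaussian field $v$. By Fourier transformation, $\nabla^jv$ has variance at most $\lambda^KL'^{-2j}$ for $j\le5$. The mean of $v$ is controlled by Lemma 4(a). By the Sobolev inequality, (6.6) holds on $B(y_0,L')$ except on an event of probability at most $e^{-M'}$. By the Gaussian tails of $v$ and the bound on the total mass in Step 1, this event contributes less than all errors below.

We claim that for $y\in B(y_0,L'/3)$,
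$$\Psi'(\emptyset,\{y\})=\mathbb E_v\,\Phi'\big(\theta,\ \varphi_0+e^{-i\theta}\kappa'(y-y_0),\ v\big)+O(\varepsilon^{3/2}L^{-2}).\tag{6.8}$$
The further atoms of Lemma 11 are covered by the error term. For old atoms and tuning atoms the claim follows from Lemma 5.

For a deleted mark, Lemma 5 leads to the Gaussian model with source $\tilde P$, multiplied by the exponential of minus the change of the minimal energy. This is exactly the Gaussian model without source, weighted by $\exp(-\langle\tilde P,\nabla u\rangle-\frac12\|\tilde P\|_{\mathsf C}^2)$.

The weight of a deleted mark also contains the nearby factors $1+k_z$ and a tuning factor $1+O(\varepsilon\ell^{O(1)})$. The admissibility conditions on $B(y,2R_{16})$ are accounted for by $\chi$. At distance $r\ge R_{16}$, the source contributes at most $KMR_{10}r^{-2}+\ell^{o(1)}/L'$ to the mean strain, by the decay of the Green function of $A$. It thus changes the mean of a stretch by $o(M)$. So the remaining indicators equal $1$ except with negligible probability, as in Section 6.4. This proves (6.8).

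Now insert the expansion of $\Phi'$ into (6.8). For fixed $v$, average over $y$ with the density $\rho'(y-y_0)$. The shifted phase is
$$\varphi(y)=\varphi_0+e^{-i\theta}\big(\kappa'(y-y_0)+v(y)\big).$$
This map is a diffeomorphism whose Jacobian is constant up to a relative error $\ell^{O(1)}/L$. The preimages of the period cells of $\Lambda$ have bounded diameter, and all other factors vary on the scale $L'$. So we may replace each $c_j$ by $\bar c_j$. By Step 3,
$$\big|\big(\rho'*\Psi'(\emptyset,\{\cdot\})\big)(y_0)-f_0\big|\le\varepsilon\ell^{-3+o(1)}L^{-2}=\varepsilon'\ell^{-9/10+o(1)}L'^{-2}.$$
This implies (3.4) at scale $L'$. $\square$

### 6.6 The first scale: Lemma 13

Here $L=L_1$, and all radii belong to this scale. We carry out the exchange of Section 5.2 with the particles in place of the old nodes.

*Parameters.* For a value $\tilde s$ near $s$, take $p,a_0,\mathsf C_0$ from Lemma 1. Put $\kappa=\sqrt\beta/a_0$ and $\mathsf C=a_0^2\mathsf C_0$. Let $A_0$ be the matrix of the form $\|\nabla u\|_{\mathsf C}^2$ on the functions that are piecewise affine on the triangular lattice of spacing $a_0$. Let
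$$c_*=\log2\pi-\tfrac12\operatorname{tr}(\log A_0)(0,0),$$
which is finite and continuous in $\tilde s$. By the intermediate value theorem there is $\tilde s=s+O(\beta^{-1}\log\beta)$ with
$$e^{\beta s}\kappa^{-2}=e^{\beta\tilde s-c_*}.$$

With this choice, $\mu_n$ gives each particle the measure $e^{-c_*}\kappa^2dx$. Up to a constant, its energy is $\beta$ times the right-hand side of Lemma 1(b) for $\tilde s$.

*Bad points.* Call a point *bad* if it is not covered by a triangle, lies in a triangle with $\beta E_T>L^3$, or is a particle not surrounded by six triangles. Draw an independent net $N$. For every node within $R_1$ of a bad point, create $12\tau$ marks with source $0$, uniformly within $L/3$ of that node. Define $\mathcal H$ from these marks as before, with $L,\tau$ in place of $L',\tau'$.

By Lemma 1, the energy near the bad points is at least $L^3/\lambda^K$ for each such node.

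On a disc without bad points the triangles form a piece of a triangular lattice. So the particles $x_m$ have coordinates $m\in\Lambda$, unique up to $\Gamma$. A chart now includes a rigid placement $\bar x_m$ of the lattice of spacing $a_0$, and the displacements $X_m=\kappa(\bar x_m-x_m)$. By Lemma 1(a), the strains are $O(L^{3/2}/\kappa)$. Passing from triangle to triangle gives amplitude at most $L^4$ on discs of radius at most $R_{15}$.

*Linear problems with particles.* Consider nodes together with some of the particles. Restrict the linear problem to functions that are piecewise affine on the placed lattice, and that equal $X_m$ at the sites of the particles that are present. Then $H$ is a matrix indexed by the other sites.

Replace $q/2$ by site terms. These equal $c_*$ at the sites of present particles, and $\frac12\operatorname{tr}(\log H-\log A_0)(m,m)$ at the other sites. Spread each site term by the normalized hat function of its site. Call the resulting energy density $h^{\rm lat}$.

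The proofs in Sections 4.2 and 4.3 apply to these problems, with the following modifications.

- The lower bound on $H$ passes to subspaces. Where nodes are absent, it is provided by the present particles. The conjugation argument gives the same decay.
- Adding a particle changes the sum of the site terms by $\log 2\pi$ minus half the logarithm of the determinant of a Schur complement. So Lemma 4(c) holds for a particle, with $\mathsf g$ the density of $u(\bar x_m)$ in the Gaussian model.
- In Lemma 5 the factor $\ell^{O(1)}$ becomes $L^3$, as there are $\lambda^KL^2$ sites within range.
- Amplitudes up to $L^{10}$ are allowed. Indeed, every error caused by a change of chart contains a factor $1/\kappa\le L^{-499}$.

When all particles and no nodes are present, $h^{\rm lat}$ agrees up to a negligible error with the mollified true density $\sum_T(\beta E_T+c_*/2)1_T/|T|$. This follows from Lemma 1(a), again because of the factor $1/\kappa$.

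*The exchange.* Add the nodes outside $\mathcal H^{R_6}$ as in Section 5.2, and give the others uniform labels and blank edges. With each added node, record the lattice coordinates, in its gauge, of the particles within distance $100R_1$.

Assign each lattice site to the node whose label $Y_z$ is nearest to it in a chart. For the nodes outside $\mathcal H^{R_7}$, regard the particles at their sites as added last. Order them by the colour of the node and then by distance from $Y_z$. This set of sites and its order depend only on the labels of the nodes.

On the support of the law, the innovations of these particles are at most $L^6$. Conversely, all innovations of this size produce amplitudes at most $L^{10}$. Whenever all resulting triangles satisfy $\beta E_T\le L^3$, they define a unique particle configuration without bad points in this region, because the placement is locally close to a rigid one. The sites label the particles, so the Poisson reference measure becomes Lebesgue measure in the $X_m$. We thus obtain (6.2), with the condition $\beta E_T\le L^3$ in place of admissibility of the old state.

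We integrate over the remaining particles and their recorded coordinates, using $h^{\rm lat}\ge-K\lambda$ near them. This costs $\exp(\lambda^KL^2)$ per node near a bad point. The energy $L^3/\lambda^K$ pays for this, and also for a factor $L^{-10}$ per mark.

Next consider the edges outside $\mathcal H^{R_8/2}$ whose stretch exceeds $L^\delta$. The identity
$$\mathbf n\cdot(X_{z'}-X_z)=\mathbf n\cdot(\xi_{z'}-\xi_z)+\int\Sigma_e:w$$
shows that the integral of $h^{\rm lat}$ near such an edge is at least $L^{2\delta}/\lambda^K$. Moreover $h^{\rm lat}\ge0$ away from the remaining particles. So we can create $12\tau$ further marks at both endpoints, again with a factor $L^{-10}$ each, and enlarge $\mathcal H$ accordingly. By the argument of Lemma 3(c), the amplitudes on and near $\mathbb T\setminus\mathcal H^{R_8}$ are now at most $a=\lambda^KL^\delta$.

*Comparison with the continuum.* We show that on this set the integral of $|h^{\rm lat}-h|$ over each Voronoi cell is negligible. The lattice problem is the piecewise affine finite element approximation of the continuum problem, with mesh size of order $1$. By the standard estimates [Ci], its error in the energy norm is at most $K\|\nabla^2u\|_2\le\lambda^Ka/L$. This settles the terms with $w$ and $\xi$.

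For $q$ we use (4.1). It expresses $q$ as the integral, over $t$ and $\nu(dy)$, of the pointwise product of $(A+t)^{-1}\rho_y$ and $(H+t)^{-1}\rho_y$. The same formula holds on the lattice, with the area-weighted sum over sites as scalar product.

The $L^2$ norms of the two functions are at most $K\min\{t^{-1/2},1/Lt\}$ and $\lambda^K\min\{L,1/Lt\}$. Their second derivatives, and $\sqrt t$ times their first derivatives, have norm at most $\lambda^K/L$. For $t\le1$, the finite element estimate, with the sum over sites as quadrature rule, therefore gives $L^2$ errors at most $\lambda^K/(L\sqrt t)$.

So the range $L^{-4}\le t\le1$ contributes an $L^1$ error of at most $\lambda^K/L$ for each $y$. The other values of $t$ contribute at most $\lambda^K/L$ to either version of $q$. By the decay estimate, only those $y$ within $R_4$ of the cell matter, and they have $\nu$-mass at most $\lambda^K$. This proves the comparison.

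*Conclusion.* The law now has the form (5.2) at scale $L_1$, without atoms and without isolated marks. We apply the operations of Section 5.3 and Lemma 10.

The estimate for $k_z$ in Section 6.4 still holds. Indeed, for admissible labels away from the marks, the strain of a triangle in the Gaussian model has mean at most $\lambda^KM$ and bounded variance. So has the innovation used when a node was added. The corresponding thresholds are $cL^{3/2}$ and $L^\delta$. There is no old net to average over.

All atoms therefore have activity $O(L^{-1/3})$, and Lemma 6 applies with $f_0=0$. So the law is standard.

A regular point is far from all bad points. Near it, particles and nodes share a chart of amplitude at most $L^{10}$. Since $\kappa\ge L^{499}$, this gives $|\Theta-\Theta_1|\le L^{-1}$. $\square$

## References

[Au] S. Aumann, Spontaneous breaking of rotational symmetry with arbitrary defects and a rigidity estimate, J. Stat. Phys. 160 (2015); arXiv:1408.5375.

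[Ba] T. Balaban, A low temperature expansion for classical N-vector models I, Comm. Math. Phys. 167 (1995).

[BCHMR] R. Bauerschmidt, D. Conache, M. Heydenreich, F. Merkl, S. Rolles, Dislocation lines in three-dimensional solids at low temperature, Ann. Henri Poincaré 20 (2019); arXiv:1811.12812.

[BK] F. Brandão, M. Kastoryano, Finite correlation length implies efficient preparation of quantum thermal states, Comm. Math. Phys. 365 (2019).

[Br] D. Brydges, Lectures on the renormalisation group, IAS/Park City Math. Ser. 16, AMS, 2009.

[CFL] N. H. Christ, R. Friedberg, T. D. Lee, Random lattice field theory: general formulation, Nucl. Phys. B 202 (1982).

[Ci] P. G. Ciarlet, The Finite Element Method for Elliptic Problems, North-Holland, 1978.

[CT] J. M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators, Comm. Math. Phys. 34 (1973).

[FP] J. Fröhlich, C.-E. Pfister, On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems, Comm. Math. Phys. 81 (1981).

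[FS] J. Fröhlich, T. Spencer, The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, Comm. Math. Phys. 81 (1981).

[Ga] A. T. Gaál, Long-range order in a hard disk model in statistical mechanics, Electron. Commun. Probab. 19 (2014); arXiv:1311.5523.

[GJ] A. Göbel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, L. Schiller, Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps, arXiv:2606.28009.

[GK] K. Gawędzki, A. Kupiainen, A rigorous block spin approach to massless lattice theories, Comm. Math. Phys. 77 (1980).

[GT] A. Giuliani, F. Theil, Long range order in atomistic models for solids, J. Eur. Math. Soc. 24 (2022); arXiv:1907.07923.

[HMR] M. Heydenreich, F. Merkl, S. Rolles, Spontaneous breaking of rotational symmetry in the presence of defects, Electron. J. Probab. 19 (2014); arXiv:1308.3959.

[HR] R. C. Heitmann, C. Radin, The ground state for sticky disks, J. Stat. Phys. 22 (1980).

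[Je] R. Jerrard, Lower bounds for generalized Ginzburg–Landau functionals, SIAM J. Math. Anal. 30 (1999).

[KT] J. M. Kosterlitz, D. J. Thouless, Ordering, metastability and phase transitions in two-dimensional systems, J. Phys. C 6 (1973).

[Me] N. D. Mermin, Crystalline order in two dimensions, Phys. Rev. 176 (1968).

[MR] F. Merkl, S. Rolles, Spontaneous breaking of continuous rotational symmetry in two dimensions, Electron. J. Probab. 14 (2009).

[MS] O. McBryan, T. Spencer, On the decay of correlations in SO(n)-symmetric ferromagnets, Comm. Math. Phys. 53 (1977).

[NH] D. R. Nelson, B. I. Halperin, Dislocation-mediated melting in two dimensions, Phys. Rev. B 19 (1979).

[Ri1] T. Richthammer, Translation-invariance of two-dimensional Gibbsian point processes, Comm. Math. Phys. 274 (2007); arXiv:0706.3637.

[Ri2] T. Richthammer, Translation-invariance of two-dimensional Gibbsian systems of particles with internal degrees of freedom, arXiv:math/0603140.

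[Sa] E. Sandier, Lower bounds for the energy of unit vector fields and applications, J. Funct. Anal. 152 (1998).

[Th] F. Theil, A proof of crystallization in two dimensions, Comm. Math. Phys. 262 (2006).

[Ue] D. Ueltschi, Cluster expansions and correlation functions, Moscow Math. J. 4 (2004).

[Yo] A. P. Young, Melting and the vector Coulomb gas in two dimensions, Phys. Rev. B 19 (1979).
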